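\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Discrete restriction to the sphere in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conditionally on Vojta's conjecture for rational points over $\Q$, we prove Bourgain's conjecture on the $L^{p}$ norms of eigenfunctions of the four-dimensional torus, for every $p$. In particular, a set $A\subseteq\Z^{4}$ of vectors of length $\sqrt{m}$ has additive energy $O_{\epsilon}(m^{\epsilon}|A|^{2})$.
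\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An eigenfunction of the Laplacian on $\T^{d}=\R^{d}/\Z^{d}$ is a trigonometric polynomial whose frequencies lie in one of the sets
\[S_{m}=\{x\in\Z^{d} : |x|^{2}=m\}.\]
In 1993, Bourgain predicted how large such a function can be \cite{bou93}.

\begin{conjecture*}[Discrete restriction to the sphere]
Let $d\ge3$, $2\le p\le\infty$ and $\epsilon>0$. If $m\ge 1$ and the frequencies of $f$ lie in $S_{m}$, then
\[\|f\|_{p}\ll_{d,p,\epsilon}m^{\epsilon}\left(1+m^{\frac{d-2}{4}-\frac{d}{2p}}\right)\|f\|_{2}.\]
\end{conjecture*}

The whole range follows from the critical exponent $p=2d/(d-2)$. To our knowledge, this exponent has not been reached for any $d\ge 3$. We reach it for $d=4$ under the following hypothesis, which is \cite[Conjecture 3.4.3]{voj87} for the field $\Q$ and its real place.

\begin{conjecture*}[Vojta]
Let $X$ be a smooth projective variety over $\Q$, $D$ a simple normal crossings divisor, $A$ an ample divisor and $\epsilon>0$. Let $\lambda_{D}$ be a Weil function for $D$ at the real place. Then
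\[\lambda_{D}(P)+h_{K_{X}}(P)\le\epsilon h_{A}(P)+O(1)\]
for all $P\in X(\Q)$ outside a proper closed subset.
\end{conjecture*}

The main step is a bound for lattice points on hyperplane sections of spheres. For a non-zero $v\in\Z^{4}$, let $\hgt(v)$ be the length of a primitive integer vector proportional to $v$.

\begin{TA}
Assume Vojta's conjecture, and let $\epsilon>0$. Let $u,n\in\Z^{4}$ have length at most $H$, with $u$ primitive. The number of non-zero $v\in\Z^{4}$ such that
\[u\cdot v=0,\qquad |v|^{2}=n\cdot v,\qquad \hgt(v)\le|u|\]
is $O_{\epsilon}(H^{\epsilon})$.
\end{TA}

Without the last condition the number of solutions can be a power of $H$. In the $L^{4}$ problem, however, this condition can always be arranged by permuting the variables, and we obtain the following.

\begin{TB}
Assume Vojta's conjecture. Then the discrete restriction conjecture holds for $d=4$ and every $p$. In particular, if the frequencies of $f$ lie in $S_{m}\subseteq\Z^{4}$, then
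\[\|f\|_{4}\ll_{\epsilon}m^{\epsilon}\|f\|_{2},\]
and for every $A\subseteq S_{m}$ the number $E(A)$ of solutions of $a_{1}+a_{2}=a_{3}+a_{4}$ in $A$ is $O_{\epsilon}(m^{\epsilon}|A|^{2})$.
\end{TB}

A proof of Vojta's conjecture was announced by L. Alp\"oge in December 2026; see the account in \cite{su26}. We do not rely on the announcement and keep the conjecture as a hypothesis. The implied constants are not effective, and we prove nothing for $d\neq4$.

Here is what we know of earlier work in dimension four, all of which is unconditional. Bourgain and Demeter obtained the conjecture for $p\le 10/3$ and for $p\ge6$ from their decoupling theorem \cite{bd15a}. At the critical exponent, they used incidences between points and hyperplanes to show that $E(A)\ll m^{\epsilon}|A|^{7/3}$ \cite{bd15b}. Mudgal lowered the exponent to $7/3-1/2766$ \cite{mud22}. The exponent $2$ of Theorem B cannot be improved, because of the trivial solutions.

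Several ideas in the proof are borrowed. Studying $E(A)$ through hyperplane sections goes back at least to \cite{bd15b}. Passing to a high fibered power, in order to obtain statements which are uniform in a family, is the method of Caporaso, Harris and Mazur \cite{chm97}; it was combined with Vojta's conjecture by Ih \cite{ih02}. Reading a greatest common divisor as a height on a blow-up is due to Silverman \cite{sil05}. As in the work of Bombieri and Pila \cite{bp89}, we first cover the points with few auxiliary curves and then count on each curve. The point specific to our problem is that the equation of the sphere forces a divisibility which, together with the condition $\hgt(v)\le |u|$, makes up for the negativity of the relative canonical class.

\subsection*{Conventions}

We fix a positive definite symmetric bilinear form $x\cdot y$ with integer values on $\Z^{4}$, and write $|x|^{2}=x\cdot x$. The statements above concern the standard form, but the proofs work for any choice; implied constants may depend on it. The form is extended bilinearly to $\C^{4}$, so that $|x|^{2}$ is a polynomial in $x$. We write $u^{\perp}$ for the hyperplane $u\cdot x=0$.

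Varieties are geometrically integral. Heights are logarithmic and defined up to $O(1)$. We use three standard facts about them, see \cite{sil87}, \cite{sil05}.
\begin{itemize}
\item[(H1)] If $\varphi$ is a morphism from a locally closed subscheme of a projective space to a projective variety and $L$ is a divisor on the target, then $|h_{L}(\varphi(P))|\ll 1+h(P)$.
\item[(H2)] The height of an effective divisor is bounded below outside its support.
\item[(H3)] Let $g_{1},g_{2}$ be multihomogeneous forms with integer coefficients on a product of projective spaces, and let $\varphi$ be a morphism from a projective variety to this product. If the inverse image of the subscheme $g_{1}=g_{2}=0$ is a Cartier divisor $F$, then for $P\notin F$
\[h_{F}(P)\ge\log\gcd\big(g_{1}(\varphi(P)),g_{2}(\varphi(P))\big)-O(1),\]
where the forms are evaluated on primitive integer coordinates.
\end{itemize}

\section{Blowing up fibered powers}\label{geometry}

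In this section we construct the varieties to which Vojta's conjecture will be applied. No conjecture is needed here.

Consider the parameter space
\[B=\{(u,(n_{0}:n),b)\in\P^{3}\times\P^{4}\times\P^{3} : u\cdot b=0\},\]
and let $B^{\circ}$ be the open subset where $|u|^{2}\neq0$ and $|u|^{2}|n|^{2}\neq(u\cdot n)^{2}$. The coordinate $n_{0}$ is there because the vector $n$ of Theorem A need not be primitive. The vector $b$ is auxiliary.

Let $T$ be a smooth projective variety over $\Q$ with a morphism $T\to B$ whose image meets $B^{\circ}$. For $k\ge1$, put
\[X=\{(t,\xi_{1},\dots,\xi_{k})\in T\times(\P^{3})^{k} : u(t)\cdot\xi_{i}=0\text{ for every }i\}.\]
This is the $k$-th fibered power of a $\P^{2}$-bundle over $T$, hence a smooth projective variety. Let $M$ and $M_{i}$ be the pullbacks of the hyperplane class along $u$ and $\xi_{i}$. Writing $K_{T}$ also for its pullback, adjunction gives
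\begin{equation}\label{canonical}
K_{X}=K_{T}+\sum_{i=1}^{k}(M-3M_{i}).
\end{equation}
We have the effective divisors
\[C_{i}=\{|\xi_{i}|^{2}=0\},\qquad L_{i}=\{n\cdot\xi_{i}=0\},\qquad D_{i}=\{b\cdot\xi_{i}=0\}\]
on $X$. Let $Y_{i}$ be the scheme-theoretic intersection of $C_{i}$ and $L_{i}$.

\subsection{Discrepancies}

Over $B^{\circ}$ the subschemes $Y_{i}$ are smooth of codimension $2$ and transversal, so blowing them up adds the exceptional divisors to the canonical class. We need to know that nothing is lost over the rest of $T$.

\begin{lemma}\label{discrepancy}
Let $\pi:X'\to X$ be a birational morphism with $X'$ smooth and projective. Every prime divisor $E$ on $X'_{\C}$ satisfies
\[\ord_{E}K_{X'/X}\ge\sum_{i=1}^{k}\min(\ord_{E}\pi^{*}C_{i},\ord_{E}\pi^{*}L_{i}).\]
\end{lemma}

\begin{proof}
Call $\mu$ the right hand side. Since $K_{X'/X}$ is effective, we may assume $\mu\ge1$. We work in an analytic neighborhood of the image of a general point of $E$. Let $\Omega$ be a local generator of the canonical bundle of $X$, and let $f_{i},g_{i}$ be local equations of $C_{i},L_{i}$.

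Say that a top form is \emph{logarithmic} if it is a wedge product of holomorphic $1$-forms and of forms $df/f$ with $f$ holomorphic. Near a general point of $E$, with $z$ an equation of $E$, each factor pulls back to a constant multiple of $dz/z$ plus a holomorphic form. Hence the pullback of a logarithmic form has at most a simple pole along $E$.

Suppose that $E$ dominates $T$. Over a point of $B^{\circ}$, the conic $|\xi|^{2}=0$ in $\P(u^{\perp})$ is smooth. The line $n\cdot\xi=0$ is the polar of the orthogonal projection of $n$ to $u^{\perp}$, which is not isotropic, so it meets the conic transversally. Therefore those among the $f_{i},g_{i}$ which vanish at our point are part of a system of coordinates, and $\Omega/\prod_{i}f_{i}g_{i}$ is logarithmic. It follows that
\[\ord_{E}K_{X'/X}\ge2\mu-1\ge\mu.\]

Suppose now that $E$ does not dominate $T$. The image of $E$ in $T$ is smooth at our point, so we may choose local coordinates $\tau_{1},\dots,\tau_{r}$ on $T$ with $\tau_{1}$ vanishing on this image. The restriction of a non-degenerate quadratic form on $\C^{4}$ to a hyperplane has rank at least $2$, so every conic in the family is smooth or nodal. By the implicit function theorem and the Morse lemma with parameters, there are fiber coordinates $x_{i},y_{i}$ on the $i$-th factor such that we may take
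\[f_{i}=1,\qquad f_{i}=x_{i}\qquad\text{or}\qquad f_{i}=x_{i}y_{i}-s_{i}(\tau).\]
In the last case
\[\frac{dx_{i}\wedge dy_{i}}{f_{i}}\equiv\frac{dx_{i}}{x_{i}}\wedge\frac{df_{i}}{f_{i}}\pmod{d\tau_{1},\dots,d\tau_{r}}.\]
Thus, in all cases, $\Omega/(\tau_{1}\prod_{i}f_{i})$ is logarithmic, and
\[\ord_{E}K_{X'/X}\ge\ord_{E}\pi^{*}\tau_{1}+\sum_{i}\ord_{E}\pi^{*}C_{i}-1\ge\mu.\qedhere\]
\end{proof}

\subsection{Choosing a model}

Let $N\subseteq X$ be the union of the divisors $C_{i}$ and of the locus $|u|^{2}=0$. Since the form is positive definite, $N$ has no real points.

\begin{corollary}\label{model}
There are a smooth projective variety $X'$ over $\Q$ and a birational morphism $\pi:X'\to X$, which is an isomorphism over $X\setminus N$, with the following properties.
\begin{enumerate}
\item The inverse image of each $Y_{i}$ is a Cartier divisor $F_{i}$.
\item $K_{X'}=\pi^{*}K_{X}+\sum_{i}F_{i}+G$, with $G$ effective and supported on $\pi^{-1}(N)$.
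\item There is a simple normal crossings divisor $D'$ on $X'$ which coincides with $\pi^{*}\sum_{i}D_{i}$ outside $\pi^{-1}(N)$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $|u|^{2}\neq0$ and $u\cdot b=0$, then $b$ is not proportional to $u$, so $b\cdot\xi=0$ is a line in $\P(u^{\perp})$. Hence $\sum_{i}D_{i}$ has simple normal crossings on $X\setminus N$. Blow up the product of the ideals of the $Y_{i}$, which changes nothing outside $N$. Then take a log resolution for the closure of $(\sum_{i}D_{i})\setminus N$ which is an isomorphism over the simple normal crossings locus \cite[Theorem 10.45]{kol13}. This gives (1) and (3). Finally, the multiplicity of $F_{i}$ along a prime divisor is the minimum of those of $\pi^{*}C_{i}$ and $\pi^{*}L_{i}$, so (2) follows from Lemma \ref{discrepancy}.
\end{proof}

\section{Lattice points on hyperplane sections}

We assume Vojta's conjecture throughout this section.

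\subsection{Trapping points in curves}

If $v$ is counted in Theorem A and $v=a\xi$ with $a\in\Z$ and $\xi$ primitive, then $a|\xi|^{2}=n\cdot\xi$. We show that the vectors $\xi$ with this divisibility property lie on a cone of bounded degree, provided that their directions stay in a thin strip.

\begin{proposition}\label{trap}
For every $0<\delta\le1$ there are $\ell$ and $H_{0}$ with the following property. Let $H\ge H_{0}$ and let $u,n,b\in\Z^{4}$ satisfy
\[u\text{ primitive},\quad n\notin\Q u,\quad b\neq0,\quad u\cdot b=0,\quad |u|,|n|\le H,\quad|b|\le H^{5}.\]
Let $\Xi$ be the set of primitive $\xi\in\Z^{4}$ such that
\[u\cdot\xi=0,\qquad|\xi|\le|u|,\qquad|\xi|^{2}\text{ divides }n\cdot\xi,\qquad|b\cdot\xi|\le H^{-\delta}|b||\xi|.\]
Then some form of degree at most $\ell$ with rational coefficients vanishes on $\Xi$ but not identically on $u^{\perp}$.
\end{proposition}

\begin{proof}
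The data define a point $t=(u,(1:n),b)\in B^{\circ}(\Q)$ of height $O(\log H)$. We prove by noetherian induction on closed subsets $W\subseteq B$ that suitable $\ell,H_{0}$ exist for all data with $t\in W$. We may assume that $W$ is integral and that $W\cap B^{\circ}(\Q)$ is dense in $W$; in particular, $W$ is geometrically integral. It is then enough to treat the data with $t$ in some dense open subset of $W$.

Let $T\to W$ be a projective resolution of singularities, and $W_{0}\subseteq W$ a dense open subset over which it is an isomorphism. By (H1) there is a constant $c$ such that
\[|h_{K_{T}}(t)|\le c\log H\]
for all data with $t\in W_{0}$ and $H\ge2$. Fix $k\ge(c+2)/\delta$, and let $X$, $X'$ be as in Section \ref{geometry}.

Take data with $t\in W_{0}$, and let $\xi_{1},\dots,\xi_{k}\in\Xi$. The rational point $(t,\xi_{1},\dots,\xi_{k})$ of $X$ is not in $N$, so it lifts to a point $P\in X'(\Q)$ outside $G$ and the $F_{i}$. By (H3) and the divisibility condition,
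\[h_{F_{i}}(P)\ge\log\gcd(|\xi_{i}|^{2},n\cdot\xi_{i})-O(1)=2\log|\xi_{i}|-O(1).\]
Since $u$ and the $\xi_{i}$ are primitive, equation \eqref{canonical}, Corollary \ref{model} and (H2) give
\begin{equation}\label{heightK}
h_{K_{X'}}(P)\ge h_{K_{T}}(t)+\sum_{i=1}^{k}\big(\log|u|-\log|\xi_{i}|\big)-O(1)\ge-c\log H-O(1).
\end{equation}

The divisor $D'-\pi^{*}\sum_{i}D_{i}$ is supported away from the compact set $X'(\R)$, so its Weil function is bounded there. Hence, if $P\notin D'$,
\begin{equation}\label{proximity}
\lambda_{D'}(P)=\sum_{i=1}^{k}\log\frac{|b||\xi_{i}|}{|b\cdot\xi_{i}|}+O(1)\ge k\delta\log H-O(1).
\end{equation}

Let $A$ be ample on $X'$. By (H1) we have $h_{A}(P)\le c'\log H$ for a constant $c'>0$ independent of the data. Apply Vojta's conjecture to $(X',D')$ with $\epsilon=1/c'$. If $P$ lies outside $D'$ and the exceptional set, then \eqref{heightK} and \eqref{proximity} yield
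\[2\log H\le(k\delta-c)\log H\le\log H+O(1),\]
so $H$ is bounded. We have thus found $H_{0}$ and a proper closed subset $Z\subseteq X$ such that, for all data with $t\in W_{0}$ and $H\ge H_{0}$, the fiber $Z_{t}$ contains the image of $\Xi^{k}$.

Choose a multihomogeneous form $\Phi(\xi_{1},\dots,\xi_{k})$ with coefficients in $\Q(W)$ which vanishes on the generic fiber of $Z$ but not on that of $X$. For $t$ in a dense open subset of $W_{0}$, the specialization $\Phi_{t}$ is defined, and vanishes on $Z_{t}$ but not identically on $X_{t}$. For such a $t$, let $j$ be minimal such that $\Phi_{t}$ vanishes on $\Xi^{j}\times(u^{\perp})^{k-j}$. Then $1\le j\le k$. By minimality, we can fix $\xi_{1},\dots,\xi_{j-1}\in\Xi$ and rational vectors $\xi_{j+1},\dots,\xi_{k}\in u^{\perp}$ so that $\Phi_{t}$, as a form in $\xi_{j}$, is not identically zero on $u^{\perp}$. This form vanishes on $\Xi$, and its degree is at most that of $\Phi$.
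\end{proof}

\subsection{Counting on curves}

Vojta's conjecture with $D=0$ implies the weak Bombieri--Lang conjecture over $\Q$, that is, the non-density of rational points on varieties of general type of positive dimension. This consequence is all we need for curves.

A scheme of finite type is called \emph{geometrically mordellic} when all its geometric subvarieties are of general type. The following result is \cite[Theorem 1.5]{av96} combined with the fibered power theorem of \cite{abr97}. It extends \cite[Theorem 1.1]{chm97}; for its use with schemes of finite type, see \cite[\S3.3]{bre21}.

\begin{theorem}[Caporaso--Harris--Mazur, Abramovich--Voloch, Abramovich]\label{uniform}
Assume the weak Bombieri--Lang conjecture over $\Q$. Let $U\to V$ be a morphism of schemes of finite type over $\Q$ with geometrically mordellic fibers. Then the number of rational points of $U_{t}$ is bounded independently of $t\in V(\Q)$.\qed
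\end{theorem}

We deduce a bound of the kind conjectured by Schmidt \cite{sch92}.

\begin{proposition}\label{curves}
Let $\Gamma\subseteq\A^{4}_{\Q}$ be a closed, geometrically integral curve of degree at most $\ell$ such that $\Gamma(\R)$ is bounded. For $H\ge 2$ and $\epsilon>0$, the number of integer points of $\Gamma$ of length at most $H$ is $O_{\ell,\epsilon}(H^{\epsilon})$.
\end{proposition}

\begin{proof}
The curve has $O_{\ell}(1)$ singular points. We may therefore assume that $\ell^{2}+1$ of the points to be counted are smooth; call $t$ the tuple which they form. The curve $\Gamma$ is cut out set-theoretically by polynomials of degree at most $\ell$. By B\'ezout's theorem, it is thus the common zero set $\Gamma_{t}$ of all polynomials of degree at most $\ell$ vanishing at the points of $t$. The tuples of $\ell^{2}+1$ distinct smooth points on a geometrically integral curve of degree at most $\ell$ form a constructible set, over which the $\Gamma_{t}$ form a constructible family.

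By spreading out and noetherian induction, we can partition this set into finitely many integral affine $\Q$-schemes $V$, each carrying the following objects:
\begin{itemize}
\item a smooth projective family $\overline{\Gamma}\to V$ of geometrically connected curves of some genus $g$, with a section given by the first point of $t$;
\item an open subscheme $\Gamma^{\circ}\subseteq\overline{\Gamma}$ and a morphism $\Gamma^{\circ}\to\A^{4}$ identifying each $\Gamma^{\circ}_{t}$ with the smooth locus of $\Gamma_{t}$;
\item a coordinate $x$ of $\A^{4}$ which is non-constant on every fiber.
\end{itemize}
We work with one such $V$, and refine the partition when needed. Notice that our point $t\in V(\Q)$ has height $O(\log H)$.

\smallskip
\emph{Genus $0$.} We may assume that $\overline{\Gamma}=\P^{1}\times V$ and $x=F/G$, where $F,G$ are binary forms of the same degree, at most $\ell$, with coefficients in $\mathcal{O}(V)$ and invertible resultant. Specialize at $t$ and clear denominators. By (H1), the coefficients become integers of size $H^{O(1)}$, and so does the resultant $\rho\neq0$.

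Since $x$ is bounded on real points, $G$ has no zero in $\P^{1}(\R)$. Let $G_{1}$ be a non-constant irreducible factor of $G$ over $\Z$; its degree is at least $2$. An integer point of $\Gamma^{\circ}_{t}$ corresponds to coprime integers $r,s$ such that $G(r,s)$ divides $F(r,s)$. Then $G(r,s)$ divides $\rho$, so $G_{1}(r,s)=q$ for one of the $O(H^{\epsilon})$ divisors $q$ of $\rho$.

If $\deg G_{1}\ge3$, this equation has $O((\deg G_{1})^{1+\omega(q)})=O(H^{\epsilon})$ coprime solutions by the theorem of Bombieri and Schmidt \cite{bs87}, where $\omega(q)$ is the number of prime factors of $q$. If $G_{1}=\alpha r^{2}+\beta rs+\gamma s^{2}$, then
\[\alpha r+\tfrac{1}{2}\big(\beta+\sqrt{\beta^{2}-4\alpha\gamma}\big)s\]
is an integer of norm $\alpha q$ in an imaginary quadratic field. The number of such integers is at most six times the number of positive divisors of $\alpha q$. Since $\alpha$ divides the non-zero leading coefficient of $G$, this is again $O(H^{\epsilon})$. In total there are $O(H^{2\epsilon})$ points.

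\smallskip
\emph{Genus $1$.} We may assume that $\overline{\Gamma}\to V$ has a nowhere vanishing vertical vector field $\partial$. Fix $k\ge1/\epsilon$. For points $P_{1},\dots,P_{k}$ in a fiber of $\Gamma^{\circ}$, let $R(P_{1},\dots,P_{k})$ be the resultant of the $k$ forms
\[\sum_{i=1}^{k}(\partial^{j}x)(P_{i})\,z_{i}^{j},\qquad j=1,\dots,k,\]
in the variables $z_{1},\dots,z_{k}$. This is a regular function on the $k$-th fibered power of $\Gamma^{\circ}$.

The function $R$ is not identically zero on any fiber. Indeed, $x$ has a pole and $\partial$ increases its order, so a general point $P$ has $(\partial^{j}x)(P)\neq0$ for $1\le j\le k$. The power sums of degrees $1,\dots,k$ in $k$ variables have no non-trivial common zero, hence $R(P,\dots,P)\neq0$.

Let $U$ be the open subset $R\neq0$, and consider the morphism
\[U\to V\times\A^{1},\qquad(t,P_{1},\dots,P_{k})\mapsto\Big(t,\sum_{i}x(P_{i})\Big).\]
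We claim that its fibers are geometrically mordellic; it is enough to check this over $\C$. Let $Y$ be a subvariety of a fiber which is not of general type. By Ueno's theorem \cite[Theorem 10.9]{uen75}, the closure of $Y$ in the abelian variety $\overline{\Gamma}_{t}^{\,k}$ is invariant under translation by an abelian subvariety of positive dimension. Let $(z_{i}\partial)_{i}$ be a non-zero tangent vector to this abelian subvariety, and let $(P_{i})_{i}\in Y$. Then
\[s\mapsto\sum_{i}x\big(P_{i}+\exp(sz_{i}\partial)\big)\]
is constant near $s=0$. Its first $k$ derivatives at $0$ are the values of the forms above, so $R(P_{1},\dots,P_{k})=0$. This contradiction proves the claim.

Suppose that $\Gamma^{\circ}_{t}$ has $\nu$ integer points of length at most $H$, and consider the $\nu^{k}$ tuples of such points. When all variables but one are fixed, $R$ either vanishes identically or has $O(1)$ zeros, uniformly in the family. By induction on the number of variables, $R$ vanishes on $O(\nu^{k-1})$ of the tuples. On the remaining ones, $\sum_{i}x(P_{i})$ takes $O(H)$ values, each of them $O(1)$ times by Theorem \ref{uniform}. Hence $\nu^{k}\ll\nu^{k-1}+H$, and $\nu\ll H^{1/k}\le H^{\epsilon}$.

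\smallskip
\emph{Genus $\ge2$.} Theorem \ref{uniform} applies to $\Gamma^{\circ}\to V$, so there are $O(1)$ points.
\end{proof}

\subsection{Cutting into strips}

We can now prove Theorem A. Fix $0<\delta\le1$. Every solution has $|v|\le|n|\le H$, so we may assume that $H$ is large in terms of $\delta$. If $n\in\Q u$, then $|v|^{2}=n\cdot v=0$ and there is nothing to count. Suppose that $n\notin\Q u$.

Choose a real two-dimensional subspace of $u^{\perp}$. Every real vector $\xi$ is orthogonal to some point of its unit circle. Thus there is a set of $O(H^{\delta})$ points $\beta$ of this circle such that every $\xi$ satisfies
\[|\beta\cdot\xi|\le\tfrac{1}{2}H^{-\delta}|\xi|\]
for at least one of them. For each $\beta$, pick $z\in\Z^{4}$ with $z=H^{2}\beta+O(1)$ and put
\[b=|u|^{2}z-(u\cdot z)u.\]
The integer vector $b$ is $|u|^{2}$ times the orthogonal projection of $z$ to $u^{\perp}$, so $b=|u|^{2}(H^{2}\beta+O(1))$. For large $H$ we get $0<|b|\le H^{5}$, and $b/|b|$ is within $\frac12H^{-\delta}$ of $\beta$. Hence every $\xi$ satisfies $|b\cdot\xi|\le H^{-\delta}|b||\xi|$ for one of these $O(H^{\delta})$ vectors $b$.

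By Proposition \ref{trap}, there are $O(H^{\delta})$ rational forms of degree at most $\ell=\ell(\delta)$, none identically zero on $u^{\perp}$, such that every $v$ counted in Theorem A is a zero of one of them. Let $\Psi$ be one of these forms, and consider the geometrically irreducible quadric surface
\[\Sigma=\{v : u\cdot v=0,\ |v|^{2}=n\cdot v\}.\]
For a general $\xi\in u^{\perp}$, the vector $(n\cdot\xi)\xi/|\xi|^{2}$ is a non-zero point of $\Sigma$. Since $\Psi$ is homogeneous, it does not vanish identically on $\Sigma$, and it cuts out a curve of degree at most $2\ell$.

The rational points on a geometric component of this curve which is not defined over $\Q$ also lie on a conjugate component, so there are $O_{\ell}(1)$ of them. The other components have bounded real locus, because $\Sigma$ does. By Proposition \ref{curves}, each of them contains $O_{\delta}(H^{\delta})$ of our points. The total is $O_{\delta}(H^{2\delta})$, and Theorem A follows since $\delta$ is arbitrary.

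\section{Eigenfunctions on $\T^{4}$}

It remains to deduce Theorem B. Let $f$ have frequencies in $S_{m}\subseteq\Z^{4}$, and put $g(x)=\max(|\hat f(x)|,|\hat f(-x)|)$. The function $g$ is even, and
\[\sigma:=\sum_{x\in S_{m}}g(x)^{2}\le2\|f\|_{2}^{2}.\]
Expanding the fourth power and changing two signs, we get
\begin{equation}\label{fourth}
\|f\|_{4}^{4}\le\sum_{\substack{x_{1},x_{2},x_{3},x_{4}\in S_{m}\\x_{1}+x_{2}+x_{3}+x_{4}=0}}g(x_{1})g(x_{2})g(x_{3})g(x_{4}).
\end{equation}
To a quadruple in this sum we attach the vectors $y_{j}=x_{1}+x_{j}$ for $j=2,3,4$. They are pairwise orthogonal: for instance,
\[2\,y_{2}\cdot y_{3}=|x_{1}+x_{2}+x_{3}|^{2}+|x_{1}|^{2}-|x_{2}|^{2}-|x_{3}|^{2}=0.\]

\subsection{The critical exponent}

If $y_{2}=0$, then $x_{2}=-x_{1}$ and $x_{4}=-x_{3}$. These quadruples contribute $\sigma^{2}$ to \eqref{fourth}, and the same holds for $y_{3}=0$ and for $y_{4}=0$.

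Let $\mathcal{Q}$ be the set of quadruples such that $y_{2},y_{3},y_{4}$ are non-zero and
\[\hgt(y_{2})\ge\max(\hgt(y_{3}),\hgt(y_{4})).\]
A permutation of $x_{2},x_{3},x_{4}$ permutes the $y_{j}$. Hence the quadruples with all $y_{j}\neq0$ contribute at most three times as much as $\mathcal{Q}$ does.

Fix $x_{1},x_{2}$ with $y_{2}\neq0$. Let $u$ be a primitive vector proportional to $y_{2}$, and let $n=x_{1}-x_{2}$. Both have length at most $2\sqrt{m}$. A quadruple of $\mathcal{Q}$ starting with $x_{1},x_{2}$ is determined by $v=y_{3}$. Since $y_{3}+y_{4}=n$, orthogonality gives
\[u\cdot v=0,\qquad v\cdot(n-v)=0,\]
while $\hgt(v)\le|u|$ by definition of $\mathcal{Q}$. By Theorem A, there are $O(m^{\epsilon})$ such quadruples.

The involution $(x_{1},x_{2},x_{3},x_{4})\mapsto(x_{3},x_{4},x_{1},x_{2})$ sends $(y_{2},y_{3},y_{4})$ to $(-y_{2},y_{3},-y_{4})$, so it preserves $\mathcal{Q}$. Therefore
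\begin{align*}
\sum_{\mathcal{Q}}g(x_{1})g(x_{2})g(x_{3})g(x_{4})
&\le\frac12\sum_{\mathcal{Q}}\big(g(x_{1})^{2}g(x_{2})^{2}+g(x_{3})^{2}g(x_{4})^{2}\big)\\
&=\sum_{\mathcal{Q}}g(x_{1})^{2}g(x_{2})^{2}\ll m^{\epsilon}\sigma^{2}.
\end{align*}
This proves that $\|f\|_{4}^{4}\ll m^{\epsilon}\|f\|_{2}^{4}$. If $\hat f$ is the indicator function of $A$, the inequality reads $E(A)\ll m^{\epsilon}|A|^{2}$.

\subsection{The other exponents}

For $2\le p\le4$ we have $\|f\|_{p}\le\|f\|_{4}$, and we are done. The classical bound $|S_{m}|\ll m^{1+\epsilon}$ and the Cauchy--Schwarz inequality give $\|f\|_{\infty}\ll m^{1/2+\epsilon}\|f\|_{2}$. Hence, for $4\le p\le\infty$,
\[\|f\|_{p}\le\|f\|_{4}^{4/p}\|f\|_{\infty}^{1-4/p}\ll m^{\frac12-\frac2p+\epsilon}\|f\|_{2},\]
which is the conjectured bound for $d=4$.

\end{document}
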